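\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ti}{\mathrm i}
\newcommand{\vt}{\vartheta}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\bS}{\mathbf S}
\newcommand{\bR}{\mathbf R}
\newcommand{\bT}{\mathbf T}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Factorization of correlation functions for the XYZ chain]{Factorization of correlation functions for the XYZ spin chain at finite length and finite temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the correlation functions of the periodic XYZ spin chain factorize. For every crossing parameter of infinite order, every length and every simple eigenvalue of the eight-vertex transfer matrix, all reduced density matrices are given by one universal polynomial formula in three inhomogeneous nearest-neighbour correlation functions. Generically, these three functions are determined by an explicit linear system that involves only the eigenvalue. The same polynomial formula holds for the infinite chain at any temperature. This is an elliptic counterpart of a theorem of Jimbo, Miwa and Smirnov on the XXZ chain.
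\end{abstract}

\maketitle

\section{Introduction}

An integrable spin chain gives up its eigenvalues much more easily than its correlation functions. For the XYZ chain, the nearest-neighbour correlations are an exception, since they are derivatives of the energy with respect to the couplings. Hagendorf and Rosengren \cite{hr} used this to express them, at the supersymmetric point and under an assumption on the $Q$-operator, through Painlev\'e VI tau functions. They asked for expressions for other correlation functions. At larger distances there is no coupling left to differentiate, and one needs a different principle.

For the XXX and XXZ chains, such a principle is known. Boos and Korepin \cite{bk} found that multiple integrals for short-range correlations reduce to polynomials in single integrals. It was later observed that this \emph{factorization} survives at finite length and at finite temperature \cite{bgks,dghk}: the polynomials stay the same, and only the functions inserted in them depend on the state. For the XXZ chain this was proved by Jimbo, Miwa and Smirnov \cite{jms}.

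Much less is known for the XYZ chain. For the ground state of the infinite chain, Boos, Jimbo, Miwa, Smirnov and Takeyama \cite{bj1,bj2} conjectured a factorized formula, which involves three transcendental functions and a trace on the Sklyanin algebra. At finite size, Frahm and Westerfeld \cite{fw} have studied factorization for the related face models. We do not know of any general theorem for the XYZ chain at finite length or temperature. The proof in \cite{jms} depends on a twist by the $\mathrm U(1)$ symmetry of the XXZ chain, and the XYZ chain has no such symmetry.

In the present work, we prove factorization for the XYZ chain. Our main result, Theorem \ref{mt}, states that the inhomogeneous density matrices of any simple eigenvalue have the form
$$D=e^{\Omega(\omega)}\one.$$
Here, $\one$ is the maximally mixed state, $\omega$ consists of the three nearest-neighbour correlation functions, and $\Omega$ is an explicit nilpotent operator, linear in $\omega$, that depends neither on the length nor on the eigenvalue. In Theorem \ref{lst}, we determine $\omega$ from the eigenvalue by a linear system with $3L(L+1)/2$ unknowns, where $L$ is the length. Neither eigenvectors nor a $Q$-operator are needed. For the homogeneous chain, it follows that the density matrix of $n$ consecutive sites is a fixed polynomial in $3n(n+1)/2$ expectation values, see Corollary \ref{hc}. In Theorem \ref{gt}, we show that the Gibbs state of the infinite chain satisfies the same identities.

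Several of our ingredients have a history. The exponential form and the idea of building $\Omega$ from traces on the Sklyanin algebra come from \cite{bj1,bj2}. We prove everything that we need about these traces, starting from the description of the algebra by Smith and Stafford \cite{ss}. The functional equation that we use is a discrete version of the reduced $q$KZ equation \cite{jmn}, introduced for the XXZ chain by Aufgebauer and Kl\"umper \cite{ak}. The new part of the argument has three steps. In \S\ref{xs}, we show that the summands of $\Omega$ are regular, commute with each other and are compatible with the functional equation. In \S\ref{oss}, we prove the theorem for a chain with a single site, where it reduces to a fact about theta functions; this chain then serves as a reference solution for all others. In \S\ref{uss}, we show that the functional equation determines the density matrices when all $n$ are considered at once. The homogeneous chain is treated in \S\ref{hs}. Appendix \ref{sa} contains the results on the Sklyanin algebra and Appendix \ref{oa} a fact about the spectrum at odd length.

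Some questions remain open. We do not evaluate $\omega$ in the infinite-lattice limit, where one expects a description by integral equations. Our density matrices are invariant under spin flips, so order parameters are not covered. Finally, when the crossing parameter has finite order, as it does in \cite{hr}, we only obtain a formula that also contains derivatives of $\omega$ with respect to that parameter, see Corollary \ref{rc}.

\section{Statement of results}

\subsection{Density matrices}

Let $V=\mathbb C^2$ and $(\sigma^0,\sigma^1,\sigma^2,\sigma^3)=(1,\sigma^z,\sigma^y,\sigma^x)$. We write $\vt_\alpha(x)=\theta_{\alpha+1}(x|\tau)$ for the Jacobi theta functions and
$$\Gamma=\pi\mathbb Z+\pi\tau\mathbb Z,\qquad h=2\eta,\qquad [x]=\vt_0(x)/\vt_0(h).$$
Congruences are modulo $\Gamma$. \emph{Unless otherwise stated, the crossing parameter $\eta$ has infinite order in $\mathbb C/\Gamma$.} The $R$-matrix of the eight-vertex model is
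$$R(x)=\frac12\sum_{\alpha=0}^3\frac{\vt_\alpha(x+\eta)}{\vt_\alpha(\eta)}\,\sigma^\alpha\otimes\sigma^\alpha.$$
Up to normalization, it is the matrix used in \cite{hr}, with $u=x+\eta$. We call an operator on $V^{\otimes n}$ \emph{even} if it commutes with the spin flips $(\sigma^\alpha)^{\otimes n}$. A function of $x$ is \emph{equivariant} in a given tensor factor if the shifts $x\mapsto x+\pi$ and $x\mapsto x+\pi\tau$ act as conjugation by $\sigma^z$ and $\sigma^x$ in that factor. For instance, $R(x)/\vt_0(x+\eta)$ is equivariant in either factor.

For a chain of length $L$ with inhomogeneities $y_1,\dots,y_L$, the monodromy matrix and the transfer matrix are
$$T_0(x)=R_{0L}(x-y_L)\dotsm R_{01}(x-y_1),\qquad \bT(x)=\tr_0T_0(x).$$
The operators $\bT(x)$ are even and commute. When all $y_m=0$, $\bT(0)$ is the cyclic shift and the XYZ Hamiltonian
$$\mathbf H=-\frac12\sum_{j=1}^L\big(J_x\sigma_j^x\sigma_{j+1}^x+J_y\sigma_j^y\sigma_{j+1}^y+J_z\sigma_j^z\sigma_{j+1}^z\big)$$
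is a linear combination of $\Id$ and $\bT(0)^{-1}\bT'(0)$. We refer to \cite{b} and \cite[\S 3.1]{hr} for the relation between the couplings and $(\eta,\tau)$.

We call a joint eigenvalue $\lambda(x)\not\equiv0$ of the $\bT(x)$ \emph{simple} if its generalized eigenspace has dimension one for even $L$ and two for odd $L$. In the odd case this is the minimum, as the spin flips anticommute. Any energy level with this multiplicity gives a simple eigenvalue. Let $\Pi$ be the corresponding spectral projector. Our object of study is
\begin{equation}\label{dd}
D(x_1,\dots,x_n)=\frac{\tr\big(\Pi\, T_1(x_1)\dotsm T_n(x_n)\big)}{\tr(\Pi)\,\lambda(x_1)\dotsm\lambda(x_n)}\in\End(V^{\otimes n}),
\end{equation}
where the indices refer to $n$ auxiliary copies of $V$ and the traces are over the chain. For the homogeneous chain and $n\leq L$, the operator $\rho_n=D(0,\dots,0)$ is the reduced density matrix of $n$ consecutive sites in the state $\Pi/\tr(\Pi)$. Since \eqref{dd} is even, $D(x)=1/2$ and
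\begin{equation}\label{od}
D(x_1,x_2)=\frac14+\omega(x_1,x_2),\qquad \omega=\sum_{\alpha=1}^3\omega_\alpha\,\sigma^\alpha\otimes\sigma^\alpha.
\end{equation}
The numbers $4\omega_\alpha(0,0)$ are the nearest-neighbour correlation functions of \cite{hr}. We write $\mathcal K$ for the span of $\sigma^\alpha\otimes\sigma^\alpha$, $1\leq\alpha\leq3$.

It will be convenient to use labels. Attach a copy $V_i$ of $V$ and a variable $x_i$ to each element of a finite set. A \emph{family} on this set assigns to each ordering $i_1\dotsm i_n$ an even operator $Y_{i_1\dotsm i_n}$ on $\bigotimes V_i$, subject to the exchange relation
\begin{equation}\label{ex}
R_{ij}(x_i-x_j)\,Y_{\dotsm ij\dotsm}=Y_{\dotsm ji\dotsm}\,R_{ij}(x_i-x_j).
\end{equation}
If no difference $x_i-x_j$ is congruent to $\pm h$, the Yang--Baxter equation and unitarity show that a family can be prescribed freely in one ordering. The \emph{left trace} over $i$ is the family obtained by applying $\tr_i$ to the orderings that begin with $i$. The \emph{right trace} uses those that end with $i$.

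A \emph{tower} is a sequence of meromorphic functions $D(x_1,\dots,x_n)$, $n\geq0$, such that the operators $D(x_{i_1},\dots,x_{i_n})$ on $V_{i_1}\otimes\dots\otimes V_{i_n}$ form a family, whose left and right traces are given by the previous member of the sequence. The functions \eqref{dd} form a tower, equivariant in each variable. In particular, $\omega$ is symmetric. Another tower is $\one=(2^{-n}\Id)_{n\geq0}$.

\subsection{Traces on the Sklyanin algebra}

Let $a,b\in\mathbb C$ and write
$$u=b-a,\qquad c=\frac{a+b-h}2,\qquad \bar x=a+b-x,\qquad \delta(x)=[x-a][b-x].$$
Let $\mathcal A(a,b)$ be the algebra generated by $S_0,\dots,S_3$, with the relations that
$$S(x)=\sum_{\alpha=0}^3\vt_\alpha(x-c)\,S_\alpha\,\sigma^\alpha$$
satisfies
\begin{gather}
\label{rss}R_{12}(x_1-x_2)S_1(x_1)S_2(x_2)=S_2(x_2)S_1(x_1)R_{12}(x_1-x_2),\\
\label{su}S(x)S(\bar x)=\delta(x).
\end{gather}
Here and below, an index on $S(x)$ indicates a copy of $V$. This is the Sklyanin algebra \cite{s1} with fixed values of its two Casimir elements. Call a monomial $S_{\alpha_1}\dotsm S_{\alpha_k}$ \emph{balanced} if $k$ is even and $\sigma^{\alpha_1}\dotsm\sigma^{\alpha_k}$ is a scalar. By a \emph{trace}, we mean a linear functional on $\mathcal A(a,b)$ that vanishes on commutators and on unbalanced monomials. With $P$ the permutation operator, let
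$$M_{ij}=P_{ij}S_i(a)S_j(b).$$

\begin{proposition}\label{tp}
If $u\not\equiv\pm h$, then for each $\omega\in\mathcal K$ there is a unique trace $\Tr_\omega$ on $\mathcal A(a,b)$ with $\Tr_\omega(M_{12})=\omega$.
\end{proposition}

This is proved in Appendix \ref{sa}. The trace of any given monomial can be computed by finite linear algebra.

For an ordering $J=k_1\dotsm k_m$, write $\bS_J=S_{k_1}(x_{k_1})\dotsm S_{k_m}(x_{k_m})$. It is invertible by \eqref{su}. Given a family $Y$ on $J$ and two further labels $i,j$, we take $a=x_i$, $b=x_j$ and define a family $X_{ij}(\omega)Y$ by
\begin{equation}\label{xd}
\big(X_{ij}(\omega)Y\big)_{ijJ}=\Tr_\omega\big(\bS_J^{-1}M_{ij}\,Y_J\,\bS_J\big).
\end{equation}
By \eqref{rss}, the ordering of $J$ is immaterial. If $\omega(x_1,x_2)$ is a symmetric $\mathcal K$-valued function and $D$ is a tower, we let
$$\Omega(\omega)D=\sum_{i<j}X_{ij}\big(\omega(x_i,x_j)\big)D,$$
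where each term acts on the member of $D$ with the labels $i$ and $j$ omitted. We will see that $\Omega(\omega)D$ is again a tower and that the $X_{ij}$ commute. Hence, $e^{\Omega(\omega)}\one$ is a finite sum over partial matchings $\mu$ of the labels,
\begin{equation}\label{ms}
\big(e^{\Omega(\omega)}\one\big)(x_1,\dots,x_n)=\sum_\mu\ \prod_{\{i,j\}\in\mu}X_{ij}\big(\omega(x_i,x_j)\big)\ 2^{2|\mu|-n}\Id.
\end{equation}

\subsection{Factorization}

We can now state our main result.

\begin{theorem}\label{mt}
For any length $L$, any inhomogeneities and any simple eigenvalue, the density matrices \eqref{dd} are given in terms of the nearest-neighbour function \eqref{od} by
\begin{equation}\label{mf}
D=e^{\Omega(\omega)}\one.
\end{equation}
\end{theorem}

To describe $\omega$, write $Z^\vee=\tr(Z)-Z$ for the adjugate of a $2\times2$ matrix. On $V\otimes V$, we let $\vee$ act on the first factor. We call the inhomogeneities \emph{generic} if $y_m-y_l\notin\Gamma+h\mathbb Z$ for $l\neq m$.

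\begin{theorem}\label{lst}
Let the inhomogeneities be generic and $\lambda$ a simple eigenvalue, such that $-\lambda$ is not an eigenvalue. Then, $\omega$ is the unique symmetric and equivariant $\mathcal K$-valued function such that $\lambda(x_1)\lambda(x_2)\omega(x_1,x_2)$ is entire and $D=1/4+\omega$ satisfies
\begin{equation}\label{te}
[y-x+h][y-x-h]\,D(y-h,x)=\big(R(y-x)D(y,x)\big)^\vee R(y-x-h)
\end{equation}
for all $x$ and for $y=y_1,\dots,y_L$.
\end{theorem}

Each function $\lambda(x_1)\lambda(x_2)\omega_\alpha(x_1,x_2)$ lies in the symmetric square of an $L$-dimensional space of theta functions, so \eqref{te} is a finite linear system. The condition on $-\lambda$ holds for generic $\eta$, see \S\ref{cs}.

\subsection{The homogeneous chain}

When all $y_m=0$, we write
$$\omega_{\alpha ij}=\partial_{x_1}^i\partial_{x_2}^j\omega_\alpha(0,0).$$

\begin{corollary}\label{hc}
There are $\End(V^{\otimes n})$-valued polynomials $\mathcal P_n$ of degree at most $n/2$ and operators $O_{\alpha ij}$ on $i+j+2$ consecutive sites, depending only on $\eta$ and $\tau$, such that for any simple eigenvalue of a homogeneous chain of length $L\geq2n$,
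\begin{equation}\label{hf}
\rho_n=\mathcal P_n\big(\langle O_{\alpha ij}\rangle:\ 1\leq\alpha\leq3,\ 0\leq i\leq j<n\big).
\end{equation}
Here, $\langle O_{\alpha ij}\rangle=\tr(\rho_{i+j+2}\,O_{\alpha ij})=\omega_{\alpha ij}$.
\end{corollary}

Since \eqref{hf} does not refer to the length, it also makes sense for the infinite chain.

\begin{theorem}\label{gt}
Let $\eta/\pi$ be real and irrational and $\tau\in\ti\mathbb R_{>0}$. Then, at every temperature, the Gibbs state of the infinite XYZ chain satisfies \eqref{hf} for all $n$. The same holds for all zero-temperature limits of these states.
\end{theorem}

For fixed $\tau$, the coefficients of $\mathcal P_n$ are meromorphic in $\eta$, and may have poles at points of finite order. This leads to the following complement.

\begin{corollary}\label{rc}
Let $\eta_0$ have finite order, with $2\eta_0\not\equiv0$, and consider a simple eigenvalue of the homogeneous chain at $\eta_0$. For $n\leq L$, $\rho_n$ is the constant term in the Laurent expansion of $\mathcal P_n(\omega_{\alpha ij})$ at $\eta=\eta_0$. Thus, it is a polynomial in the $\omega_{\alpha ij}$ and finitely many of their $\eta$-derivatives, with coefficients independent of $L$ and of the eigenvalue.
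\end{corollary}

This applies to the supersymmetric ground state studied in \cite{hr}, where $\eta_0=\pi/3$ and $L$ is odd. That eigenvalue is simple by \cite{hl}.

\section{The operators $X_{ij}$}\label{xs}

\subsection{Singlet identities}

Let $|s\rangle=|{\uparrow\downarrow}\rangle-|{\downarrow\uparrow}\rangle$ and $E=|s\rangle\langle s|=1-P$. Then, $Z_1|s\rangle=Z_2^\vee|s\rangle$ and $\langle s|Z_1=\langle s|Z_2^\vee$. We will use without comment that
\begin{gather*}
R(0)=P,\qquad R(-h)=-E,\qquad R(x)R(-x)=[h+x][h-x],\\
R(x)^\vee=-R(-x-h),\qquad S(x)^\vee=-S(\bar x-h).
\end{gather*}
Let $\Pi_\alpha$ be the orthogonal projector onto $\sigma_2^\alpha|s\rangle$. The spectral decomposition of $R$ is
\begin{equation}\label{bell}
R(x)=[x+h]\sum_{\alpha=0}^3\frac{\vt_\alpha(x/2-\eta)}{\vt_\alpha(x/2+\eta)}\,\Pi_\alpha.
\end{equation}
Indeed, the eigenvalues on the two sides have the same quasi-periods for $2\Gamma$, the same four zeroes and the same value at $0$. In particular, $\Ker R(h)=\mathbb C|s\rangle$.

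From \eqref{su} we obtain
\begin{equation}\label{qd}
S_1(x)S_2(x-h)|s\rangle=-\delta(x)|s\rangle,\qquad \langle s|S_1(x-h)S_2(x)=-\delta(x)\langle s|.
\end{equation}
The same holds for $R(x-y)$ in place of $S(x)$, with $a=y-h$ and $b=y+h$. Next, write $S(x)=\sum S_\alpha s_\alpha(x)$ with numerical matrices $s_\alpha$. Taking adjugates in \eqref{su} gives
\begin{equation}\label{cu}
\sum_{\alpha,\beta}S_\alpha S_\beta\,s_\beta(x-h)s_\alpha(\bar x-h)=\delta(x).
\end{equation}

Since $S(a)S(b)=0$, we can factor
$$M_{ij}=S_j(a)P_{ij}S_j(b)=-\iota\varpi,\qquad \iota=S_j(a)|s_{ij}\rangle,\quad \varpi=\langle s_{ij}|S_j(b).$$
As $b-c=\eta+u/2$ and $a-c=\eta-u/2$, it follows from \eqref{bell} that
\begin{equation}\label{ri}
\begin{split}
\varpi R_{ij}(u)&=[h+u]\langle s_{ij}|S_j(b-h)=[h+u]\langle s_{ji}|S_i(a),\\
R_{ij}(-u)\,\iota&=[h-u]\,S_i(b)|s_{ji}\rangle.
\end{split}
\end{equation}
The next lemma allows us to move a third label past the pair $ij$.

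\begin{lemma}\label{ml}
For $u\not\equiv0,\pm h$ and $g(x)=[x-a+h][x-b+h]$,
\begin{subequations}
\begin{align}
\label{ma}\varpi\,S_k(x)R_{jk}(x-b)R_{ik}(x-a)&=g(x)\,S_k(x-h)\,\varpi,\\
\label{mb}R_{ik}(x-b)R_{jk}(x-a)S_k(x)\,\iota&=g(x)\,\iota\,S_k(x-h).
\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
The two sides of \eqref{ma} have the same quasi-periodicity in $x$. The left-hand side vanishes at $x=b-h$, since $S_j(b)S_k(b-h)|s_{jk}\rangle=0$ by \eqref{qd}. At $x=a-h$, it is a multiple of
$$\varpi\,S_k(a-h)R_{jk}(-u-h)|s_{ik}\rangle=-\varpi R_{ij}(u)S_k(a-h)|s_{ik}\rangle,$$
which vanishes by \eqref{ri} and \eqref{qd}. After division by $g$, the difference of the two sides is therefore of the form $\sum_\alpha\vt_\alpha(x-h-c)C_\alpha\sigma_k^\alpha$. Since $\vt_\alpha(b-h-c)\neq0$, it is enough to check $x=b$. There, by \eqref{ri}, the left-hand side is
$$\langle s_{ij}|P_{jk}S_k(b)R_{ik}(u)S_j(b)=[h+u]\langle s_{ij}|P_{jk}S_k(b-h)S_j(b).$$
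By \eqref{qd}, we may replace $P_{jk}=1-E_{jk}$ by $1$, which gives the right-hand side.

The transpose of $S(x)$ satisfies \eqref{rss} and \eqref{su} over the opposite algebra. Applying \eqref{ma} to it, with $a$ and $b$ interchanged, gives \eqref{mb}.
\end{proof}

\subsection{Basic properties}

For $I=k_1\dotsm k_m$, let
$$\bS_I^-=S_{k_1}(x_{k_1}-h)\dotsm S_{k_m}(x_{k_m}-h),\qquad \bar\bS_I^-=\frac{S_{k_m}(\bar x_{k_m}-h)}{\delta(x_{k_m})}\dotsm\frac{S_{k_1}(\bar x_{k_1}-h)}{\delta(x_{k_1})}.$$
We often suppress $\omega$ from the notation. If $x_p-x_q=\pm h$ for one pair of labels, we may restrict a family to the orderings in which $p$ precedes $q$. These are still related by invertible exchanges, and the results below extend to this case by continuity.

\begin{proposition}\label{xp}
We have $X_{ij}=X_{ji}$ and
\begin{equation}\label{xg}
(X_{ij}Y)_{IijJ}=-\Tr_\omega\big(\bS_J^{-1}\,\iota\,\bar\bS_I^-\,Y_{IJ}\,\bS_I^-\,\varpi\,\bS_J\big).
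\end{equation}
Moreover, $X_{ij}$ has the following properties.
\begin{enumerate}[\rm(i)]
\item The left and right traces of $X_{ij}Y$ over $i$ and over $j$ vanish. The left and right traces over any other label commute with $X_{ij}$.
\item If $\omega$ and $Y$ are equivariant in their variables, then so is $X_{ij}(\omega)Y$.
\item If $\omega$ is holomorphic and $Y$ is holomorphic in all orderings, then $X_{ij}(\omega)Y$ is holomorphic in all orderings, except for simple poles at $x_k\equiv x_i$ and $x_k\equiv x_j$, $k\neq i,j$.
\end{enumerate}
\end{proposition}

\begin{proof}
To move the first label $k$ of $J$ past $ij$, we conjugate by $R_{ik}(a-x_k)R_{jk}(b-x_k)$. We then apply \eqref{ma} at $x_k$ and \eqref{mb} at $\bar x_k$. The factor $g(x_k)g(\bar x_k)$ cancels the scalar from the unitarity relation, so \eqref{xg} follows by induction. By \eqref{ri}, conjugating \eqref{xg} with $R_{ij}(a-b)$ interchanges $(i,a)$ and $(j,b)$. Hence, $X_{ij}=X_{ji}$.

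(i) The left trace over $i$ vanishes since $\tr_iM_{ij}=S_j(a)S_j(b)=0$. For the right trace over $j$, take $J$ empty in \eqref{xg} and write $\iota=-S_i(b-h)|s_{ij}\rangle$ and $\varpi=-\langle s_{ij}|S_i(a-h)$. By the cyclicity of $\Tr_\omega$, the result contains the sum \eqref{cu} at $x=b$, which is zero. The right trace over the last label of $J$ commutes with $X_{ij}$ by cyclicity, and the left trace over the first label of $I$ does so by \eqref{cu}.

(ii) Equivariance in $x_k$, $k\neq i,j$, is immediate from \eqref{xd}. For $x_i$, let $(\gamma,\sigma,m(x))$ be $(\pi,\sigma^z,1)$ or $(\pi\tau,\sigma^x,e^{\ti x})$. For a suitable constant $C$, the matrix $Cm(x)S(x)\sigma$ has the form of $S(x)$ and satisfies \eqref{rss} and \eqref{su}, with $a$ replaced by $a+\gamma$. This identifies the traces on $\mathcal A(a,b)$ and $\mathcal A(a+\gamma,b)$. Up to a scalar independent of $J$, the substitution conjugates \eqref{xd} by $\sigma_j\prod_{k\in J}\sigma_k$. As \eqref{xd} is even, this is the same as conjugation by $\sigma_i$. The case of empty $J$ shows that $\omega$ is transformed in the same way.

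(iii) First consider \eqref{xg}. The denominators $\delta(x_k)$ give the stated poles. By Lemma \ref{pl}, $\Tr_\omega$ is holomorphic for $u\not\equiv\pm h$ and has at most a simple pole at $u=h$. Its residue is a multiple of the trace in a representation where $S(a)=0$, and thus $\iota=0$. Hence, \eqref{xg} is regular at $u=h$. The other points $u\equiv\pm h$ follow by symmetry and (ii). For an arbitrary ordering, \eqref{ex} might introduce a pole at $x_p-x_q\equiv\pm h$. However, there is always an ordering of the form $IijJ$ or $IjiJ$ with $p$ and $q$ in the given relative order, and we can reach it without exchanging $p$ and $q$.
\end{proof}

Suppose that $x_q=x_p+h$. We say that a family $Y$ has \emph{singlet part} $Y'$ if $\langle s_{pq}|Y_{\dotsm pq\dotsm}=Y'\langle s_{pq}|$. By \eqref{qd} for $R$, this does not depend on the position of $pq$.

\begin{lemma}\label{sl}
Let $x_q=x_p+h$.
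\begin{enumerate}[\rm(i)]
\item If $p,q\notin\{i,j\}$ and $Y$ has singlet part $Y'$, then $X_{ij}Y$ has singlet part $X_{ij}Y'$.
\item If exactly one of $p,q$ is in $\{i,j\}$, then $X_{ij}Y$ has singlet part $0$.
\item The singlet part of $X_{pq}(\omega)Y$ is $\nu Y$, where $\langle s|\omega=\nu\langle s|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is clear from \eqref{xd} and \eqref{qd}. For (ii), if $(p,q)=(j,k)$, we use the ordering $ijk\dotsm$ and find the factor $\langle s_{jk}|S_k(a-h)S_j(a)=0$. If $(p,q)=(k,i)$, we use $kij\dotsm$ and find $\langle s_{ki}|\iota\,S_k(b)=\pm S(a)S(b)=0$. For (iii), note that $\langle s|\iota=2\vt_0(\eta-u/2)S_0$ vanishes at $u=h$. Hence, only the polar part of $\Tr_\omega$ contributes. It comes from a one-dimensional representation, in which $\bS_J$ is a scalar. The singlet part is thus a multiple of $Y$, and empty $J$ identifies the factor.
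\end{proof}

\subsection{The shift operator}

Let $i'$ be a new label with $x_{i'}=x_i-h$. A family containing $i$ and $i'$, in this order, is \emph{null} if $R_{ii'}(h)G_{\dotsm ii'\dotsm}=0$. By the Yang--Baxter equation, the position of $ii'$ is irrelevant. An operator with image in the singlet equals $E$ times either of its two partial traces. Hence, each family $Y$ on $\{i\}\cup J$ is the right trace over $i'$ of a unique null family, namely $G_{Jii'}=E_{ii'}Y_{Ji}$. We define $A_iY$ as the left trace of $G$ over $i$. It is a family on $\{i'\}\cup J$.

To make this explicit, let $J=k_1\dotsm k_m$ and $\bR_i=R_{ik_m}(x_i-x_{k_m})\dotsm R_{ik_1}(x_i-x_{k_1})$. Then, $\bR_i\bR_{i'}G_{ii'J}=G_{Jii'}\bR_i\bR_{i'}$, and \eqref{qd} gives
\begin{equation}\label{ae}
\prod_{k\in J}[x_i-x_k+h][x_i-x_k-h]\cdot E_{ii'}(A_iY)_{i'J}=E_{ii'}\,\bR_i\,Y_{iJ}\,\bR_{i'}.
\end{equation}
Taking $\tr_i$ and moving $\bR_{i'}$ through the singlet, we obtain
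\begin{equation}\label{af}
(A_iY)_{i'J}=\tr_i\big(\tilde\bR_J^{-1}\,Y_{iJ}\,E_{ii'}\,\tilde\bR_J\big),
\end{equation}
where $\tilde\bR_J=R_{ik_1}(x_{k_1}-x_i)\dotsm R_{ik_m}(x_{k_m}-x_i)$. Thus, $A_i$ is $2\Gamma$-periodic in $x_i$. For two labels, it preserves $\mathcal K$, and \eqref{te} is the statement $A_1D(y,x)=D(y-h,x)$.

By \eqref{rss}, the operator $X_{kl}$ with $k,l\neq i,i'$ maps null families to null families. It commutes with the traces over $i$ and $i'$, so
\begin{equation}\label{axc}
A_iX_{kl}=X_{kl}A_i,\qquad k,l\neq i.
\end{equation}

In Appendix \ref{sa}, we recall the $d$-dimensional representation $U_d$ of $\mathcal A(b-dh,b)$. Let $X_{ij}^{(d)}$ denote \eqref{xd} for the trace in $U_d$.

\begin{lemma}\label{fl}
Let $u=dh$ with $d\geq1$, and let $Z$ be an operator such that
$$R_{ij}(-u)Z_{ijJ}=\Tr_{U_d}\big(\bS_J^{-1}S_i(b)E_{ij}S_j(b)\,Y_J\,\bS_J\big).$$
Then, $[h+u][h-u]\,A_iZ=-[u]\,X_{i'j}^{(d+1)}Y$. For $d=1$, the operator on the left is understood as a limit; it involves $Z$ only through $R_{ij}(-h)Z_{ijJ}$.
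\end{lemma}

\begin{proof}
Let $W_k(x)=S_k(x)R_{ik}(x-a)$, acting on $U_d\otimes V_i\otimes V_k$. By \eqref{af},
$$[h+u][h-u]\,(A_iZ)_{i'jJ}=\Tr_{U_d\otimes V_i}\big(\mathbf W_J^{-1}N\,Y_J\mathbf W_J\big),\qquad N=S_i(b)E_{ij}E_{ii'}W_j(b).$$
The operators $W_k$ preserve $U_{d+1}=\Ker S_i(a)\subseteq U_d\otimes V_i$, where they act as $[x-a]S'_k(x)$, with $S'$ the matrix $S$ for $U_{d+1}$. Since $N$ maps into this subspace, we may take the trace over $U_{d+1}$ only. By \eqref{sp}, $S'_j(a-h)=-S_i(b)E_{ij}$. Moreover, the vanishing of the antisymmetrizer on $V^{\otimes3}$ gives $E_{ij}E_{ii'}=E_{ij}-E_{ij}E_{i'j}$. Using $S'(a-h)S'(b)=0$, we conclude that on $U_{d+1}$,
$$N=[u]\,S'_j(a-h)E_{i'j}S'_j(b).$$
This is $-[u]M_{i'j}$ for the representation $U_{d+1}$.
\end{proof}

\begin{proposition}\label{cp}
For all $\omega,\omega'\in\mathcal K$ and distinct labels $i,j,k,l$,
\begin{gather}
\label{ax}A_iX_{ij}(\omega)=X_{i'j}(A_i\omega),\\
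\label{xx}X_{ij}(\omega)X_{kl}(\omega')=X_{kl}(\omega')X_{ij}(\omega).
\end{gather}
\end{proposition}

\begin{proof}
Both identities are linear in $\omega$, with coefficients that are $2\Gamma$-periodic in $x_i$. By Lemma \ref{dl}, it is enough to prove them for the traces in $U_d$, $d\geq2$. It follows from \eqref{ri} and Lemma \ref{fl} that
\begin{equation}\label{axd}
A_iX_{ij}^{(d)}=-\frac{[dh]}{[(d+1)h]}\,X_{i'j}^{(d+1)},\qquad d\geq2.
\end{equation}
This includes the case of empty $J$, so it proves \eqref{ax}.

By \eqref{axd} and \eqref{axc}, \eqref{xx} for $U_d$ implies \eqref{xx} for $U_{d+1}$. It remains to treat $d=2$. Let $\tilde A_i$ be the limit of $[h+u][h-u]A_i$ as $u\to h$. The case $d=1$ of Lemma \ref{fl} shows that, if $Z$ has singlet part $Y$ at $(i,j)$, then $\tilde A_iZ=X_{i'j}^{(2)}Y$. Any $Y$ arises in this way, from $Z_{ijJ}=E_{ij}Y_J/2$. By Lemma \ref{sl}(i), $X_{kl}Z$ has singlet part $X_{kl}Y$. Hence, the limit of \eqref{axc} gives
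$$X_{i'j}^{(2)}X_{kl}Y=\tilde A_iX_{kl}Z=X_{kl}\tilde A_iZ=X_{kl}X_{i'j}^{(2)}Y.\qedhere$$
\end{proof}

\section{Computation of the density matrices}

\subsection{Analytic properties}

Let $\omega$ be a symmetric and equivariant $\mathcal K$-valued meromorphic function. By Proposition \ref{xp}, $\Omega(\omega)$ maps equivariant towers to equivariant towers. By \eqref{xx}, any two such operators commute, and \eqref{ms} holds.

\begin{lemma}\label{rl}
If $\omega$ and $D$ are holomorphic whenever the variables avoid a discrete $\Gamma$-periodic set, then so is $\Omega(\omega)D$. If $\lambda(x_1)\lambda(x_2)\omega(x_1,x_2)$ is entire, then so is $\lambda(x_1)\dotsm\lambda(x_n)\,(e^{\Omega(\omega)}\one)(x_1,\dots,x_n)$.
\end{lemma}

\begin{proof}
By Proposition \ref{xp}(iii), the only new singularities are simple poles at $x_p\equiv x_q$. By equivariance and \eqref{ex}, we may assume that $x_p=x_q$ and that $p$ and $q$ are adjacent. Since $R(0)=P$, the relation \eqref{ex} says that the leading Laurent coefficient is unchanged when $x_p$ and $x_q$ are interchanged. The order of the pole is thus even, and hence zero. For the second statement, note that each variable occurs in at most one factor $\omega$ in each term of \eqref{ms}.
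\end{proof}

We say that a tower \emph{satisfies the shift equation at $y$} if, for all $n$,
\begin{equation}\label{se}
A_1D(y,x_2,\dots,x_n)=D(y-h,x_2,\dots,x_n).
\end{equation}

\begin{lemma}\label{phl}
For generic inhomogeneities,
\begin{equation}\label{tt}
\bT(y_m)\bT(y_m-h)=\prod_{l=1}^L[y_m-y_l+h][y_m-y_l-h]\neq0,
\end{equation}
and the tower \eqref{dd} satisfies the shift equation at each $y_m$.
\end{lemma}

\begin{proof}
At the site $m$, the product $T_1(y_m)T_2(y_m-h)$ contains the factor $-P_{1m}E_{2m}=-E_{12}P_{1m}$. Commuting $R_{12}(h)$ through the other sites, we see that it annihilates the product from the left. Taking the trace over $V_1\otimes V_2$ and using \eqref{qd} gives \eqref{tt}. It also follows that $D(y_m,y_m-h,x_2,\dots,x_n)$ is a null family, and its two traces are the two functions in \eqref{se}.
\end{proof}

\subsection{The chain with one site}\label{oss}

\begin{proposition}\label{op}
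Theorem \emph{\ref{mt}} holds for $L=1$.
\end{proposition}

\begin{proof}
In this case, $\lambda(x)$ is a multiple of $\vt_0(x-c)$, where $c=y_1-\eta$. The two sides of \eqref{mf} agree for $n\leq2$. Suppose that they first differ for some $n\geq3$, and let $Z$ be their difference for this $n$.

By Lemma \ref{rl}, $Z\prod_k\vt_0(x_k-c)$ is entire. By equivariance, it is a linear combination of the functions $\bigotimes_k\vt_{\alpha_k}(x_k-c)\sigma^{\alpha_k}$. It can therefore be written as $\varphi\big(S_1(x_1)\dotsm S_n(x_n)\big)$, where $\varphi$ is a linear functional on words of length $n$ in the letters $S_\alpha$. By \eqref{ex}, $\varphi$ respects the relations \eqref{rss}. The left and right traces of $Z$ vanish, so $\varphi$ annihilates all words that begin or end with $S_0$.

Now let $x_2=x_1+h$, and let $\nu$ be the eigenvalue of $1/4+\omega(x_1,x_2)$ on the singlet. By \eqref{qd}, the singlet part of $D$ is $\nu D(x_3,\dots,x_n)$. By \eqref{ms} and Lemma \ref{sl}, the same holds for $e^{\Omega(\omega)}\one$. Hence, $Z$ has singlet part $0$, which means that $\varphi$ annihilates all multiples of the Casimir elements. It is thus a functional on the space $\mathcal B_n$ of Appendix \ref{sa}, and $\varphi=0$ by Lemma \ref{bl}(i).
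\end{proof}

We can now transfer the shift equation from two labels to any number of labels.

\begin{proposition}\label{shp}
Let $\omega$ be as in the first statement of Lemma \emph{\ref{rl}}, with $y$ and $y-h$ outside the singular set. If \eqref{te} holds at $y$, then $e^{\Omega(\omega)}\one$ satisfies the shift equation at $y$.
\end{proposition}

\begin{proof}
Let $D^y$ and $\omega^y$ be the functions \eqref{dd} and \eqref{od} for the chain with $L=1$ and $y_1=y$, and let $\omega'=\omega-\omega^y$. By Proposition \ref{op},
$$e^{\Omega(\omega)}\one=e^{\Omega(\omega')}e^{\Omega(\omega^y)}\one=e^{\Omega(\omega')}D^y.$$
By Lemma \ref{phl}, $D^y$ satisfies the shift equation at $y$. Subtracting the two instances of \eqref{te} gives $A_1\omega'(y,x)=\omega'(y-h,x)$. It then follows from \eqref{axc} and \eqref{ax} that $\Omega(\omega')$ preserves the shift equation at $y$.
\end{proof}

If \eqref{te} holds for all $y$, we obtain a solution of the reduced $q$KZ equation. A statement of this kind was conjectured in \cite{bj1}, but we have not compared our formula with that one term by term.

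\subsection{Uniqueness}\label{uss}

\begin{proposition}\label{up}
Under the assumptions of Theorem \emph{\ref{lst}}, \eqref{dd} is the only equivariant tower $D$ such that its member with $n=0$ equals $1$, the functions $F=\lambda(x_1)\dotsm\lambda(x_n)D$ are entire, and the shift equation holds at $y_1,\dots,y_L$.
\end{proposition}

\begin{proof}
Let $D$ be such a tower. We first claim that
\begin{equation}\label{nc}
R_{ij}(x_i-x_j)F_{\dotsm ij\dotsm}=0,\qquad x_i=y_m,\quad x_j=y_m\pm h.
\end{equation}
Insert \eqref{se} in \eqref{ae}, take $j$ as the first label of $J$ and let $x_j\to y_m\pm h$. After multiplication by $\lambda(x_j)$, the left-hand side tends to zero. On the right, $\bR_{i'}$ remains invertible, and so do all factors of $\bR_i$ other than $R_{ij}$. The operator $\bR_iF_{iJ}$ does not act on $V_{i'}$, so it vanishes if its product with $E_{ii'}$ does. This gives \eqref{nc} for $ij$ in the first position, and then \eqref{ex} gives it in general.

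Let $\rho=D(y_1,\dots,y_L)$, viewed as an operator on the chain. Our second claim is that $\rho=\Pi/\tr(\Pi)$. Introduce a label $0$ with variable $x$ and keep $x_m=y_m$ for $1\leq m\leq L$. By \eqref{ex},
$$Y(x)=\lambda(x)\,T_0(x)^{-1}D_{1\dotsm L0}=\lambda(x)\,D_{01\dotsm L}\,T_0(x)^{-1}.$$
We can also write this function as
$$R_{01}^{-1}\dotsm R_{0m}^{-1}\,\lambda(x)D_{1\dotsm m\,0\,m+1\dotsm L}\,R_{0,m+1}^{-1}\dotsm R_{0L}^{-1},$$
where $R_{0l}=R_{0l}(x-y_l)$. By \eqref{nc}, it is regular at $x=y_m\pm h$. Hence, $Y$ is entire and equivariant in $V_0$. By Liouville's theorem, it is constant and acts trivially on $V_0$. The right and left traces over $0$ now give
$$\bT(x)Y=\lambda(x)\rho=Y\bT(x).$$
With $C=\bT(y_1)/\lambda(y_1)$, it follows that $\bT(x)\rho=\lambda(x)C\rho$. Taking $x=y_1-h$ and using \eqref{tt} gives $C^2\rho=\rho$. Thus, $\bT(x)(1-C)\rho=-\lambda(x)(1-C)\rho$. Since $-\lambda$ is not an eigenvalue, $C\rho=\rho$ and $\bT(x)\rho=\lambda(x)\rho$. In the same way, $\rho\bT(x)=\lambda(x)\rho$. As $\rho$ is even, has trace $1$, and the spin flips act irreducibly on the eigenspace, the claim follows.

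Finally, let $Z$ be the difference of the functions $F$ for two such towers. We prove that $Z=0$ by induction on $n$, so we may assume that its left and right traces vanish. Consider the statement that $Z$ vanishes whenever $k$ of its variables equal $k$ distinct inhomogeneities. If $k=n\leq L$, it is true, since $D$ is then obtained from $\rho$ by exchanges and traces. If $k>L$, it is vacuous. We proceed by descending induction on $k$.

Let $k<n$, specialize $k$ variables to $y_m$, $m\in K$, and consider $Z$ as a function of the last variable $x$, the others being generic. It vanishes at $y_m$ for $m\notin K$, by the induction hypothesis. At $x=y_m-h$ with $m\in K$, it is a null family by \eqref{nc}, with vanishing right trace, so it vanishes there too. We have found $L$ incongruent zeroes, with sum $\sum y_m-2k\eta$. Expand $Z$ in the matrices $\sigma^\alpha$ of the last factor. The component $\alpha=0$ is the right trace, and hence zero. Each other component is a theta function of order $L$. Unless it vanishes, its zeroes sum to $\sum y_m-L\eta$ plus a non-zero half-period. This is impossible, since $\eta$ has infinite order. The case $k=0$ gives $Z=0$.
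\end{proof}

\subsection{Proof of Theorems \ref{mt} and \ref{lst}}\label{cs}

Suppose first that the assumptions of Theorem \ref{lst} hold, and let $\omega$ be any function with the properties listed there. By Lemma \ref{rl} and Propositions \ref{shp} and \ref{up}, $e^{\Omega(\omega)}\one$ equals \eqref{dd}. The case $n=2$ shows that $\omega$ is the function \eqref{od}. Conversely, \eqref{od} has these properties by Lemma \ref{phl}. This proves Theorem \ref{lst}, and Theorem \ref{mt} under the same assumptions.

We remove the assumptions by continuity. As $\eta\to0$, the operator $\vt_0(\eta)^L\bT(x)$ tends to a non-zero scalar. Thus, $\det(\bT(x)\otimes\Id+\Id\otimes\bT(x))$ does not vanish identically, and parameters for which no two eigenvalues are opposite form a dense open set. Given a simple eigenvalue, the projector $\Pi$ extends analytically to nearby parameters. The spin flips act irreducibly on its image, so it still belongs to a simple eigenvalue. We may therefore approximate $(\eta,y_1,\dots,y_L)$ by parameters for which \eqref{mf} is already proved. By Lemma \ref{pl}, the operators $X_{ij}$ are continuous in $\eta$ at points of infinite order, so \eqref{mf} passes to the limit. \qed

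\section{The homogeneous chain}\label{hs}

\subsection{Proof of Corollaries \ref{hc} and \ref{rc}}

For the homogeneous chain, $\lambda(0)\neq0$, so $D$ and $\omega$ are holomorphic near the origin. Let $\Delta=\prod_{p<q}(x_p-x_q)$. In each term of \eqref{ms}, a given difference $x_p-x_q$ occurs at most once as a denominator, and the other $R$-matrices needed to change the ordering are invertible near the origin. Hence, $\Delta$ times each term is a polynomial in the $\omega_\alpha(x_p,x_q)$, with universal coefficients that are holomorphic near the origin. Now, $\rho_n$ is the coefficient of $x_1^{n-1}x_2^{n-2}\dotsm x_n^0$ in $\Delta D$. This defines $\mathcal P_n$, and only derivatives of order less than $n$ in each variable occur.

To construct $O_{\alpha ij}$, let $D^{(\kappa)}$ be the Taylor coefficient of a tower at a multi-index $\kappa$. Since $R(0)=P$, the relation \eqref{ex} shows that permuting $\kappa$ changes $D^{(\kappa)}$ by a universal linear function of coefficients of lower total order. Moreover, $D^{(\kappa)}=\tr_{n+1}D^{(\kappa,0)}$, whereas $\tr_{n+1}D^{(\kappa')}=0$ if the last entry of $\kappa'$ is non-zero. If $\kappa\neq0$, we can take for $\kappa'$ a permutation of $(\kappa,0)$. Thus, $D^{(\kappa)}$ is a linear function of lower-order coefficients with one more variable. By induction, it is a universal linear function of $\rho_{n+|\kappa|}$. The case $n=2$ completes the proof of Corollary \ref{hc}.

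For Corollary \ref{rc}, extend the eigenvalue analytically in $\eta$, as in \S\ref{cs}. Then, $\rho_n$ and $\omega_{\alpha ij}$ are holomorphic at $\eta_0$, and the coefficients of $\mathcal P_n$ are meromorphic by Lemma \ref{pl}. The identity $\rho_n=\mathcal P_n(\omega_{\alpha ij})$ holds on a dense set, and we compare constant terms. \qed

\subsection{Proof of Theorem \ref{gt}}

We use the fact that most eigenstates look locally thermal, an idea that we take from \cite{bkl}. A one-dimensional spin chain with finite-range interaction has a unique Gibbs state $\langle\cdot\rangle_\beta$ at each inverse temperature $\beta$. It is the limit of the periodic Gibbs states $\langle\cdot\rangle_{\beta,L}$, and it is clustering, see \cite{a} and \cite[\S 6.2]{br}.

Let $O$ be a Hermitian local operator with $\langle O\rangle_\beta=0$, and let $O_M$ be the average of $M$ consecutive translates of $O$. On the ring, $O_L$ is the average of all translates of $O_M$. By convexity,
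$$\limsup_{L\to\infty}\,\langle O_L^2\rangle_{\beta,L}\leq\langle O_M^2\rangle_\beta,$$
and the right-hand side tends to zero as $M\to\infty$.

Let $L$ be odd. By Lemma \ref{ol}, $\langle\cdot\rangle_{\beta,L}=\sum_kp_k\langle\cdot\rangle_k$ is a convex combination of translation-invariant states that satisfy \eqref{hf}. We have
$$\sum_kp_k\langle O\rangle_k^2=\sum_kp_k\langle O_L\rangle_k^2\leq\langle O_L^2\rangle_{\beta,L}\to0.$$
Apply this to a basis of centred Hermitian operators on $2n$ sites. It follows that we can choose $k=k(L)$ so that $\langle\cdot\rangle_k$ converges to $\langle\cdot\rangle_\beta$ on these sites. The identity \eqref{hf} is preserved under this limit, and under any further limit in $\beta$. \qed

\appendix

\section{The Sklyanin algebra}\label{sa}

\subsection{Two facts about theta functions}

Let $\mathcal S$ be the graded algebra defined by \eqref{rss} alone. It does not depend on $c$. In $\mathcal S$, we have $S(x)S(\bar x)=K(x-c-\eta)$, where
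$$K(v)=\sum_{\alpha=0}^3\vt_\alpha(\eta+v)\vt_\alpha(\eta-v)S_\alpha^2.$$
The elements $K(v)$ span the two-dimensional space $\mathcal Z$ of quadratic Casimir elements \cite{s1}. The algebra $\mathcal A(a,b)$ is the quotient in which $\mathcal Z$ acts by the non-zero functional
$$\chi_u\big(K(v)\big)=[u/2+v][u/2-v].$$
The four elements $S_\alpha^2$ are linearly independent, and $S_1^2$, $S_2^2$ span a complement to $\mathcal Z$ in their span.

We need the following theorem of Smith and Stafford \cite[Thm.\ 5.4]{ss}, written in the parametrization of \cite{s2}. The algebra $\mathcal B=\mathcal S/\mathcal Z\mathcal S$ is a twisted homogeneous coordinate ring of $\mathbb C/\Gamma$. That is, $S_\alpha$ corresponds to a non-zero multiple of $\vt_\alpha(2z)$, a product $f_1\dotsm f_n$ of elements of degree one corresponds to
$$f_1(z)f_2(z+\eta)\dotsm f_n(z+(n-1)\eta),$$
and this identifies $\mathcal B_n$ with the full $4n$-dimensional space of theta functions with the same quasi-periods.

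\begin{lemma}\label{bl}
Let $n\geq3$. Then, \emph{(i)} $\mathcal B_n=S_0\mathcal B_{n-1}+\mathcal B_{n-1}S_0$, and \emph{(ii)} $\mathcal B_n$ is spanned by commutators.
\end{lemma}

\begin{proof}
The two subspaces in (i) consist of the functions divisible by $\vt_0(2z)$ and by $\vt_0(2z+2(n-1)\eta)$. These have no common zero. The subspaces thus have dimension $4n-4$ and their intersection has dimension $4n-8$, which proves (i).

For (ii), let $\mathcal R\subset\mathcal B_1\otimes\mathcal B_1$ be the eight-dimensional kernel of the multiplication. It consists of the functions $g(z,w)=\sum f_i(z)f_i'(w)$ that vanish at $w=z+\eta$. For $f\in\mathcal B_{n-2}$, the element
$$\sum f_i'ff_i=f(z+\eta)\,g(z+(n-1)\eta,z)$$
is a sum of commutators, since $\sum f_if_i'=0$. Suppose that $g(z+(n-1)\eta,z)$ vanishes identically. For fixed $r$, the theta function $g(z,r-z)$ has order eight, and its zeroes sum to $4r$ unless it is zero. It vanishes at the eight points where $2z\equiv r-\eta$ or $2z\equiv r+(n-1)\eta$, whose sum is $4r+2(n-2)\eta$. Hence, $g=0$. It follows that $g(z+(n-1)\eta,z)$ runs through a full space of theta functions of order eight. By \cite[Thm.\ 6]{m}, products of theta functions of orders $8$ and $4n-8$ span the space of order $4n$.
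\end{proof}

\subsection{Finite-dimensional representations}

Fix $b$. We construct representations $U_d$ of $\mathcal A(b-dh,b)$ by the usual fusion procedure. Let $U_1=\mathbb C$, with $S(x)=[x-a]$. Given $U_d$, with $a=b-dh$, consider
$$W_k(x)=S_k(x)R_{0k}(x-a)\qquad\text{on }U_d\otimes V_0\otimes V_k.$$
It satisfies \eqref{rss}, and \eqref{rss} also shows that it preserves $U_{d+1}=\Ker S_0(a)\subseteq U_d\otimes V_0$. It vanishes on this subspace at $x=a$, since $W_k(a)=P_{0k}S_0(a)$. Hence, $S'(x)=W(x)/[x-a]$ is entire on $U_{d+1}$. By its quasi-periodicity and \eqref{qd}, it defines a representation of $\mathcal A(a-h,b)$. Note that
\begin{equation}\label{sp}
S'_k(a-h)=S_k(a-h)E_{0k}=-S_0(b)E_{0k}.
\end{equation}
The map $v\mapsto S_0(b)\,v\otimes|s_{0k}\rangle$ is injective on $U_d$, because $\vt_\alpha(b-c)\neq0$ and the $S_\alpha$ have no common kernel. Thus, $\Ker S'_k(a-h)=\Ker E_{0k}$, and by induction $U_d=\operatorname{Sym}^{d-1}V$. Contracting the last two factors with $\langle s|$ identifies $(U_d\otimes V)/U_{d+1}$ with $U_{d-1}$. By \eqref{qd}, $W(x)$ acts there as $[x-a+h]$ times the matrix $S(x)$ of $U_{d-1}$.

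The spin flips act on $U_d$, so the matrix trace vanishes on unbalanced monomials of even degree. Setting it to zero in odd degree, we obtain a trace $\Tr_{U_d}$ in our sense. Let $t_\alpha(d)=\Tr_{U_d}(S_\alpha^2)$.

Write $z=u/2=d\eta$, and let $\mathcal E$ be the field of $\Gamma$-periodic meromorphic functions of $z$. As $\eta$ has infinite order, we can view $\mathcal E$ as a field of sequences, defined for large $d$.

\begin{lemma}\label{il}
The four sequences $t_\alpha(d)/\vt_0(z)^2$ span a three-dimensional space over $\mathcal E$.
\end{lemma}

\begin{proof}
Call this space $\mathcal V$. The identity $\Tr_{U_d}K(v)=d\,[z+v][z-v]$ shows that $d\in\mathcal V$. At $v=z$, it gives a linear relation, so $\dim\mathcal V\leq3$.

Fix generic $x_1,x_2$, and let $G_d$ and $\Lambda(p)$ be the eigenvalues on $|s_{12}\rangle$ of $\Tr_{U_d}S_1(x_1)S_2(x_2)$ and of $\tr_0R_{01}(x_1-p)R_{02}(x_2-p)$. With $\phi(p)=[x_1-p][x_2-p]$, the decomposition of $U_d\otimes V$ gives
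$$\Lambda(a)G_d=\phi(a)G_{d+1}+\phi(a-h)G_{d-1},\qquad G_0=0,\quad G_1=\phi(b-h).$$
Let $w=(x_1+x_2+h)/2$ and $Q(p)=\vt_0(p-w)$. Then,
$$\Lambda(p)Q(p)=\phi(p)Q(p-h)+\phi(p-h)Q(p+h).$$
Indeed, both sides have the same quasi-periods, vanish at $p=w$, and agree at $p=x_1$ and $p=x_2$ by \eqref{bell}. It follows by induction that
$$\frac{G_d}{Q(b)Q(b-dh)}=\sum_{k=1}^d\frac{\phi(b-kh)}{Q(b-kh)Q(b-kh+h)}.$$
The function $\phi(p)/Q(p)Q(p+h)$ is elliptic, with simple poles at $w$ and $w-h$. In terms of the Weierstrass function $\zeta$, it equals $c_0+c_1(\zeta(p-w)-\zeta(p+h-w))$ with $c_1\neq0$. The sum is thus $c_0d+c_1g_w$, where $g_w=\zeta(b-w-2z)-\zeta(b-w)$. On the other hand,
$$G_d=\sum_\alpha\pm\vt_\alpha(x_1-c)\vt_\alpha(x_2-c)\,t_\alpha(d),\qquad c=b-z-\eta,$$
and comparing quasi-periods shows that $G_d/Q(b-2z)\in\mathcal V$. Hence, $g_w\in\mathcal V$. For another value $w'$, the difference $g_w-g_{w'}$ is a non-zero element of $\mathcal E$, so $1\in\mathcal V$.

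It remains to show that $1$, $d$ and $g_w$ are independent. A $\Gamma$-periodic discrete set that is invariant under translation by $\eta$ is empty. So if $f\in\mathcal E$ and $f(z+\eta)-f(z)$ is constant, then $f$ has no poles and is constant. In particular, $d\notin\mathcal E$. Suppose that $g_w=f_0+df_1$, with $f_0,f_1\in\mathcal E$. Taking differences in $d$ shows first that $f_1$ is constant, and then that $g_w-f_0$ has constant differences and hence no poles. This is impossible, as its residues in a period cell sum to $-2$.
\end{proof}

\subsection{Proof of Proposition \ref{tp}}

Let $\mathcal H$ be the span of the balanced monomials in $\mathcal S/[\mathcal S,\mathcal S]$. It is a graded module over the polynomial ring $\mathbb C[\mathcal Z]$. By Lemma \ref{bl}(ii), $\mathcal H/\mathcal Z\mathcal H$ vanishes in degrees above two. Hence, $\mathcal H$ is generated by $1$, $S_1^2$ and $S_2^2$.

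These generators are free. To see this, apply $\Tr_{U_d}$ to a homogeneous relation between them. We obtain an $\mathcal E$-linear relation between $d$, $t_1(d)/\vt_0(z)^2$ and $t_2(d)/\vt_0(z)^2$, which span the space in Lemma \ref{il}. Thus, the coefficients of the relation vanish at every $\chi_u$. As $\chi_u$ takes infinitely many values up to scaling, they are zero.

It follows that the traces on $\mathcal A(a,b)$ form a three-dimensional space, for every $u$. Since $\chi_u\neq0$, a trace is determined by the numbers $t_\alpha=\Tr(S_\alpha^2)$. They range over the hyperplane
\begin{equation}\label{hp}
\sum_\alpha m_\alpha=0,\qquad m_\alpha=\vt_\alpha(\eta+u/2)\vt_\alpha(\eta-u/2)\,t_\alpha,
\end{equation}
and the trace depends holomorphically on $(u,t_0,\dots,t_3)$. Since $P\,\sigma^\alpha\otimes\sigma^\alpha=1-2\Pi_\alpha$, we have
\begin{equation}\label{tm}
\Tr(M_{12})=-2\sum_\alpha m_\alpha\Pi_\alpha.
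\end{equation}
For $u\not\equiv\pm h$, the theta functions in \eqref{hp} are non-zero, so this is a bijection from traces to $\mathcal K$. \qed

\begin{lemma}\label{pl}
The trace $\Tr_\omega$ is holomorphic in $u$ for $u\not\equiv\pm h$. At $u=h$, it has at most a simple pole, with residue proportional to $\Tr_{U_1}$. Its value on a given monomial is meromorphic in $\eta$, and is holomorphic in $(\eta,\tau)$ near points where $\eta$ has infinite order and $u\not\equiv\pm h$.
\end{lemma}

\begin{proof}
At $u=h$, only the coefficient of $t_0$ in \eqref{hp} vanishes, and the zero is simple. The residue is therefore a trace with $t_1=t_2=t_3=0$, and so is $\Tr_{U_1}$. For the last statement, note that expressing a monomial through the generators of $\mathcal H$ amounts to solving a finite linear system with coefficients analytic in $(\eta,\tau)$. When $\eta$ has infinite order, the matrix of the system is surjective and the coefficients of the generators are unique. We now apply Cramer's rule.
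\end{proof}

\begin{lemma}\label{dl}
Let $f(a)$ be a linear functional on $\mathcal K$ that is meromorphic and $2\Gamma$-periodic in $a$. If $f(b-dh)$ annihilates $\Tr_{U_d}(M_{12})$ for all large $d$, then $f=0$.
\end{lemma}

\begin{proof}
By \eqref{hp} and \eqref{tm}, the three coordinates of $\Tr_{U_d}(M_{12})/\vt_0(z)^4$ span the space in Lemma \ref{il}. They are thus independent over $\mathcal E$, which contains the coefficients of $f(b-2z)$.
\end{proof}

\section{The spectrum at odd length}\label{oa}

The generic double degeneracy used in the next proof is known from separation of variables \cite{nt}. We include a short direct argument.

\begin{lemma}\label{ol}
Let $\eta$ and $\tau$ be as in Theorem \emph{\ref{gt}} and let $L$ be odd. For the homogeneous chain, $V^{\otimes L}$ is an orthogonal sum of two-dimensional subspaces on which $\bT(x)$ acts by scalars. Their orthogonal projectors $\Pi$ are even and satisfy \eqref{mf}, and hence \eqref{hf} for $2n\leq L$.
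\end{lemma}

\begin{proof}
For the inhomogeneous chain,
$$\bT(y_m)=R_{m,m-1}\dotsm R_{m1}\,R_{mL}\dotsm R_{m,m+1},\qquad R_{ml}=R_{ml}(y_m-y_l).$$
We claim that, for generic parameters, these operators have simple joint spectrum on the subspace with an even number of down spins. By analyticity, it is enough to check this in a limit. Let $e^{\ti\pi\tau}\to0$ and then $\operatorname{Im}(y_{m+1}-y_m)\to+\infty$. Up to normalization, $\bT(y_m)$ tends to the diagonal operator $e^{-\ti\eta g_m}$, where
$$g_m=\sigma_m^z\Big(\sum_{l<m}\sigma_l^z-\sum_{l>m}\sigma_l^z\Big).$$
When $\eta/\pi$ is irrational, the eigenvalues determine the integers $g_m$. With $H_m=\sum_{l\leq m}\sigma_l^z-\sum_{l>m}\sigma_l^z$, we have $\sigma_m^zH_m=g_m+1$ and $\sigma_{m+1}^zH_m=g_{m+1}-1$. Since $L$ is odd, $H_m\neq0$. Hence, the $g_m$ determine the spins up to a global flip, which changes the parity of the number of down spins. This proves the claim.

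Thus, all eigenvalues are simple for a dense set of parameters with $\eta$ real and $\tau,y_1,\dots,y_L$ imaginary. For such parameters, $R(y_m-y_l)^\dagger=R(y_l-y_m)$, so each $\bT(y_m)$ is a multiple of a unitary operator and the projectors $\Pi$ are orthogonal. We let the parameters tend to those of the given homogeneous chain, with $\eta/\pi$ irrational, along a sequence for which all the projectors converge. The limiting eigenvalues do not vanish at $x=0$, so \eqref{mf} passes to the limit by Lemma \ref{pl}. The proof of Corollary \ref{hc} then applies without change.
\end{proof}

\end{document}
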